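\documentclass[11pt]{amsart}
\usepackage[text={14.06cm,22.84cm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Cs}{C^\infty_{0,\sigma}}
\newcommand{\step}[1]{\smallskip\noindent\emph{\underline{Step #1.}}}

\begin{document}

\title[Liouville theorems and blow-up in domains]{Liouville theorems and blow-up for the Navier-Stokes equations in the half-space and in arbitrary domains}
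\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the three-dimensional Navier-Stokes equations with no-slip boundary condition which blow up at Leray's rate, that is, whose $L^q$ norm is $O((T-t)^{-\frac12(1-\frac3q)})$, $3<q<\infty$. Zooming in on such a singularity yields a nonzero mild ancient solution with the same rate in $\R^3$ or in $\R^3_+$. We prove the converse. One such ancient solution in $\R^3$ produces blow-up in every open set, at any finitely many prescribed interior points, from smooth compactly supported data and without force. One such solution in $\R^3_+$ does the same at prescribed points of any $C^2$ boundary. Neither self-similarity nor any spectral property is assumed. Thus blow-up at Leray's rate, in the interior or on the boundary, is equivalent to the failure of the corresponding Liouville theorem, whatever the domain and the force. The proof rests on: (i) the construction of a compact scale invariant family of ancient solutions, (ii) the multiplicative ergodic theorem and (iii) a variational locality estimate for the Stokes semigroup.
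\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier-Stokes equations in an open set $\Omega\subseteq\R^3$,
\begin{equation}\label{e.ns}
\left\{
\begin{aligned}
\partial_tu-\Delta u+\nabla p&=-\nabla\cdot(u\otimes u)+f,\quad\nabla\cdot u=0&&\mbox{in }(0,T)\times\Omega,\\
u&=0\quad\mbox{on }(0,T)\times\partial\Omega,\qquad u|_{t=0}=u_0&&\mbox{in }\Omega.
\end{aligned}
\right.
\end{equation}
Leray \cite{Leray} showed that the $L^q$ norm, $q>3$, of a solution in $\R^3$ which blows up at time $T$ is at least $c(T-t)^{-\frac12(1-\frac3q)}$. Maekawa, Miura and Prange \cite[Corollary 1.1]{MMP} proved, also in the half-space, that this amount is already present in a ball of radius $\sqrt{T-t}$. The standard way to approach singularities which attain this rate is to rescale them and to look for a Liouville theorem for the resulting ancient solution \cite{KNSS,SS}. Our goal is to show that nothing is lost in this reduction. If the Liouville theorem fails, then singularities form from smooth data in every domain, wherever we want them to.

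\subsection{Outline of our results}

Throughout, $u_0\in H^1_{0,\sigma}(\Omega)$ and $f\in L^\infty(0,T;L^2(\Omega))$. A \emph{solution} is a mild solution in $C([0,T);L^4)$. It coincides with every Leray-Hopf solution with the same data, see Section \ref{sec.setting}. We say that $u$ \emph{blows up at Leray's rate} at time $T$ if
\begin{equation}\label{e.rate}
\sup_{t<T}\|u(t)\|_{L^4}=\infty\qquad\mbox{and}\qquad\sup_{t<T}\,(T-t)^{\frac18}\|u(t)\|_{L^4}<\infty,
\end{equation}
and that $u$ \emph{concentrates} at $x_0\in\overline\Omega$ if, for some $K>0$,
\begin{equation*}
\limsup_{t\uparrow T}\,(T-t)^{\frac18}\|u(t)\|_{L^4(\Omega\cap B(x_0,K\sqrt{T-t}))}>0.
\end{equation*}
We call $\Omega$ \emph{regular} if it is $\R^3$, $\R^3_+$ or a bounded smooth domain. In a regular domain the exponent $4$ in \eqref{e.rate} can be replaced by any $q\in(3,\infty)$, with the matching power of $T-t$ (Lemma \ref{lem.exponent}).

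The letter $G$ always stands for $\R^3$ or $\R^3_+$. We denote by $\cA(G)$ the set of mild solutions $U\in C((-\infty,0);L^q_\sigma(G))$ of the unforced equations in $G$ such that
\begin{equation}\label{e.ancient}
\sup_{t<0}|t|^{\frac12(1-\frac3q)}\|U(t)\|_{L^q}<\infty\qquad\mbox{for some }q\in(3,\infty).
\end{equation}
This class contains the mild ancient solutions with the Type I bound $|U(x,t)|\leq M/(|x|+\sqrt{|t|})$. It also contains the backward self-similar, discretely self-similar and rotated self-similar solutions with profile bounded in $L^q$. The \emph{Liouville theorem in $G$} is the statement $\cA(G)=\{0\}$.

\subsubsection*{From ancient solutions to blow-up}
An interior point of $\Omega$ is said to be \emph{modelled on} $\R^3$. A boundary point near which $\Omega$ is the region above a $C^2$ graph is said to be modelled on $\R^3_+$. Given such points $x_j$, we fix rotations $Q_j$, taking $e_3$ to the inner normal when $x_j\in\partial\Omega$, and we set
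\begin{equation*}
[w]_{j,T}(x):=T^{-\frac12}Q_j\,w\big(T^{-\frac12}Q_j^{-1}(x-x_j)\big).
\end{equation*}
All vector fields are extended by zero to $\R^3$. Here is our main result.

\begin{theorem}\label{thm.main}
Let $\Omega\subseteq\R^3$ be any open set. Let $x_1,\ldots,x_J\in\overline\Omega$ be distinct points, modelled on $G_1,\ldots,G_J$, and assume that $\cA(G_j)\neq\{0\}$ for each $j$. Then there exist $\alpha>0$, nonzero $U_j\in\cA(G_j)$ and finite-dimensional spaces $Y_j\subseteq\Cs(G_j)$, all depending only on $G_1,\ldots,G_J$, with the following property.

For every $a\in H^1_{0,\sigma}(\Omega)$, every $f\in L^\infty(0,1;L^2(\Omega))$ and every sufficiently small $T>0$, there are $\psi_j\in Y_j$, bounded independently of $T$, such that the solution of \eqref{e.ns} with
\begin{equation*}
u_0=a+\sum_{j=1}^J[\psi_j]_{j,T}
\end{equation*}
exists on $[0,T)$ and satisfies
\begin{equation}\label{e.asymptotic}
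\Big\|u(t)-\sum_{j=1}^J\big[U_j(\tfrac tT-1)\big]_{j,T}\Big\|_{L^4(\R^3)}\leq C(T-t)^{-\frac18}\Big(1-\frac tT\Big)^{\alpha}.
\end{equation}
The fields $[\psi_j]_{j,T}$ belong to $\Cs(\Omega)$. The solution blows up at Leray's rate at time $T$ and concentrates exactly at $x_1,\ldots,x_J$. Outside any neighborhood of these points it belongs to the Serrin class $L^8(0,T;L^4)$.
\end{theorem}

Theorem \ref{thm.main} is proved in Section \ref{sec.construction}. Note that finitely many parameters compensate for any change of the domain, of the force and of the background $a$.

\subsubsection*{Equivalence with the Liouville theorems}
Together with a rescaling argument, Theorem \ref{thm.main} gives the following characterization.

\begin{theorem}\label{thm.equiv}
{\rm (i)} The following statements are equivalent.
\begin{itemize}
\item[(a)] $\cA(\R^3)\neq\{0\}$.
\item[(b)] In some regular domain and for some force, a solution blows up at Leray's rate and concentrates at an interior point.
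\item[(c)] For every open set $\Omega$ and every $x_0\in\Omega$, there is $u_0\in\Cs(\Omega)$ whose unforced solution blows up at Leray's rate and concentrates exactly at $x_0$.
\end{itemize}
{\rm (ii)} The following statements are equivalent.
\begin{itemize}
\item[(a)] $\cA(\R^3_+)\neq\{0\}$.
\item[(b)] In some regular domain and for some force, a solution blows up at Leray's rate and concentrates at a boundary point.
\item[(c)] For every regular domain $\Omega$ and every $x_0\in\partial\Omega$, there is $u_0\in\Cs(\Omega)$ whose unforced solution blows up at Leray's rate and concentrates exactly at $x_0$.
\end{itemize}
{\rm (iii)} In the half-space, or in a given bounded smooth domain, no solution blows up at Leray's rate if and only if both Liouville theorems hold.
\end{theorem}

In particular no geometric property of a smooth boundary, such as convexity, can favor or prevent these singularities. Moreover, a force which has been used to create one can always be dispensed with.

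\begin{corollary}\label{cor}
Assume that $\cA(\R^3)\neq\{0\}$, and let $f=0$.

{\rm (i)} For every nonempty open set $\Omega$, the data in $\Cs(\Omega)$ whose solution blows up in finite time are dense in $L^2_\sigma(\Omega)$.

{\rm (ii)} There is $u_0\in\Cs(\R^3_+)$ whose solution blows up at a time $T$ and satisfies $\|u(t)\|_{L^q(\R^3_+)}\leq C_q(T-t)^{-\frac12(1-\frac3q)}$ for all $3<q\leq\infty$. Hence the rate in the concentration estimate of \cite{MMP} is attained for every $q>3$.
\end{corollary}

\subsubsection*{What is not proved}
We do not decide either Liouville theorem. According to Lei and Ren \cite[Section 1.3]{LR}, Alp\"oge and Buckmaster have announced unforced Type I blow-up through a backward discretely self-similar profile. We have not examined that work, and none of our proofs uses it. Any nonzero mild solution of this kind in $\R^3$, with a bounded profile tending to zero at infinity, belongs to $\cA(\R^3)$ (Remark \ref{rem.decay}). Our theorems would then give unforced blow-up in every open set, with no further information on the profile. To our knowledge, whether $\cA(\R^3_+)=\{0\}$ is open. Finally, our method does not cover the rate $\|u(t)\|_{L^\infty}\leq C(T-t)^{-\frac12}$ in the absence of any spatial decay.

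\subsection{Comparison to other works}

\subsubsection*{Liouville theorems}
That blow-up produces a nonzero mild bounded ancient solution is due to Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} in $\R^3$, and to Seregin and \v Sver\'ak \cite{SS} in $\R^3_+$. These papers conjecture that such solutions are constant, respectively zero. The Liouville theorems above are special cases of the two conjectures. Exactly self-similar elements of $\cA(\R^3)$ vanish by \cite{NRS,Tsai}.

The closest earlier result is that of Albritton and Barker \cite{AB}. They proved that a Type I singularity of a \emph{local} suitable weak solution exists if and only if there is a nontrivial mild bounded ancient solution in $\R^3$ with Type I decay. Their notion of Type I is wider than ours, but their singular solution is not required to satisfy a boundary condition or to have finite energy. Imposing these conditions perturbs the solution, and the difficulty is that the singularity may be unstable.

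\subsubsection*{Localization and gluing}
For a self-similar or discretely self-similar solution, one can hope to absorb perturbations through the spectral theory of a single linearized operator. For forward self-similar solutions, truncation and gluing were carried out by Jia and \v Sver\'ak \cite{JS} and by Albritton, Bru\'e and Colombo \cite{ABC}. A general element of $\cA(G)$ has no periodicity in $\log|t|$ and no uniform decay in the similarity variable, and there is no reason for the linearized equations to have an exponential dichotomy. We replace it by a better ancient solution, and we replace eigenvalues by Lyapunov exponents, in the spirit of Ruelle \cite{Ruelle}.

\subsubsection*{Blow-up with a force}
Finite time blow-up with a smooth force was obtained by OpenAI \cite{OpenAI}, see also \cite{LR}. That solution is compactly supported, so it can be placed inside any domain, together with its force. It blows up faster than Leray's rate, and Theorem \ref{thm.equiv} does not apply to it.

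\subsection{Overview of the paper}
Section \ref{sec.prelim} fixes the setting. Section \ref{sec.local} shows that the Stokes semigroups of two domains which nearly agree in a large ball nearly agree on localized data. In Section \ref{sec.compact} we extract from $\cA(G)$ a compact family which is invariant under a dilation and decays at a uniform rate. In Section \ref{sec.linear} we invert the equations linearized at a typical member of this family. Theorem \ref{thm.main} then follows from a contraction argument in Section \ref{sec.construction}. Theorem \ref{thm.equiv} and Corollary \ref{cor} are proved in Section \ref{sec.equiv}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Notations}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing, $B_r=B(0,r)$ and $v\odot w=v\otimes w+w\otimes v$. We use the uniformly local norm
\begin{equation*}
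\|w\|_{L^4_{uloc}}:=\sup_{x\in\R^3}\|w\|_{L^4(B(x,1))}.
\end{equation*}
The space $\Cs(\Omega)$ consists of the smooth divergence-free fields compactly supported in $\Omega$. Its closures in $L^p(\R^3)$ and $H^1(\R^3)$ are $L^p_\sigma(\Omega)$ and $H^1_{0,\sigma}(\Omega)$. We repeatedly use that, for $t<0$,
\begin{equation}\label{e.beta}
\int_{-\infty}^t(t-s)^{-k}|s|^{-l}\,ds=C|t|^{1-k-l}\qquad\mbox{if }k<1<k+l.
\end{equation}

\subsection{Functional setting and notion of solutions}\label{sec.setting}
Let $\Omega$ be any open set. The Stokes operator ${\bf A}_\Omega$ is the self-adjoint operator in $L^2_\sigma(\Omega)$ associated with the Dirichlet form on $H^1_{0,\sigma}(\Omega)$. Let $\mathbb P_\Omega$ be the orthogonal projection of $L^2(\R^3)$ onto $L^2_\sigma(\Omega)$. We define
\begin{equation*}
S_\Omega(t):=e^{-t{\bf A}_\Omega}\mathbb P_\Omega,\qquad\langle O_\Omega(t)F,\varphi\rangle:=\langle F,\nabla S_\Omega(t)\varphi\rangle,
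\end{equation*}
so that $O_\Omega(t)=-e^{-t{\bf A}_\Omega}\mathbb P_\Omega\nabla\cdot$ is the Oseen operator. Both operators act on $L^2(\R^3)$, whatever $\Omega$ is. The spectral theorem and the identity $O_\Omega(t)=S_\Omega(\frac t2)O_\Omega(\frac t2)$ give
\begin{equation}\label{e.L2}
\begin{aligned}
\|S_\Omega(t)\varphi\|_2+t^{\frac12}\|\nabla S_\Omega(t)\varphi\|_2&\leq C\|\varphi\|_2,\\
t^{\frac12}\|O_\Omega(t)F\|_2+t\|\nabla O_\Omega(t)F\|_2&\leq C\|F\|_2.
\end{aligned}
\end{equation}
By interpolation and the Sobolev embedding in $\R^3$,
\begin{equation}\label{e.oseen}
t^{\frac{23}{28}}\|O_\Omega(t)F\|_{7/2}+t^{\frac78}\|O_\Omega(t)F\|_4+t^{\frac{15}{16}}\|O_\Omega(t)F\|_{\dot H^{7/8}}\leq C\|F\|_2.
\end{equation}
These constants do not depend on $\Omega$.

A solution of \eqref{e.ns} is a field $u\in C([0,T);L^4(\R^3))$ such that
\begin{equation}\label{e.mild}
u(t)=S_\Omega(t)u_0+\int_0^tS_\Omega(t-s)f\,ds+\int_0^tO_\Omega(t-s)(u\otimes u)\,ds.
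\end{equation}
The first two terms are bounded in $H^1$ on bounded time intervals. On each $[0,T']$ with $T'<T$, such a field is a weak solution which satisfies the energy equality, and it is unique among Leray-Hopf solutions by Serrin's criterion \cite[Chapters IV and V]{Sohr}.

If $\Omega$ is regular, then $S_\Omega$ extends to a bounded strongly continuous semigroup on $L^p_\sigma(\Omega)$, and for $1<r\leq p<\infty$ and $w\in L^r_\sigma(\Omega)$,
\begin{equation}\label{e.LpLq}
\begin{aligned}
\|S_\Omega(t)w\|_p+t^{\frac12}\|\nabla S_\Omega(t)w\|_p&\leq Ct^{-\frac32(\frac1r-\frac1p)}\|w\|_r,\\
\|O_\Omega(t)F\|_p&\leq Ct^{-\frac12-\frac32(\frac1r-\frac1p)}\|F\|_r,
\end{aligned}
\end{equation}
see \cite{Kato,Ukai,Giga}. An ancient solution $U$ in $G$ is called mild if
\begin{equation}\label{e.mildancient}
U(t)=S_G(t-t_0)U(t_0)+\int_{t_0}^tO_G(t-s)(U\otimes U)\,ds\qquad\mbox{for all }t_0<t<0.
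\end{equation}

\subsection{Three elementary lemmas}

\begin{lemma}\label{lem.exponent}
Every $U\in\cA(G)$ satisfies \eqref{e.ancient} for all $q\in(3,\infty)$, and
\begin{equation}\label{e.duhamel}
U(t)=\int_{-\infty}^tO_G(t-s)(U\otimes U)\,ds.
\end{equation}
Likewise, if a solution in a regular domain satisfies $\|u(t)\|_q=O((T-t)^{-\frac12(1-\frac3q)})$ as $t\uparrow T$ for one $q\in(3,\infty)$, then it does so for all such $q$.
\end{lemma}

\begin{proof}
Letting $t_0\to-\infty$ in \eqref{e.mildancient} gives \eqref{e.duhamel}. By \eqref{e.LpLq} with $r=\frac q2$ and \eqref{e.beta}, the bound for $q$ implies the bound for every $p$ such that $\frac2q-\frac13<\frac1p\leq\frac2q$ and $3<p<\infty$. Finitely many such steps reach any exponent in $(3,\infty)$. For $u$ one argues in the same way, starting Duhamel's formula from a positive time. The linear terms are then bounded.
\end{proof}

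We put ${\sf M}(U):=\sup_{t<0}|t|^{\frac18}\|U(t)\|_4$ and $\cA_M(G):=\{U\in\cA(G):{\sf M}(U)\leq M\}$. Conversely, a field with ${\sf M}(U)<\infty$ which satisfies \eqref{e.duhamel} belongs to $\cA(G)$.

By \eqref{e.oseen} and \eqref{e.beta}, if $\|F(s)\|_2\leq|s|^{-\frac14}$ for $s<0$, then in any open set the field $w(t)=\int_{-\infty}^tO_\Omega(t-s)F\,ds$ satisfies
\begin{equation}\label{e.gain}
|t|^{\frac1{14}}\|w(t)\|_{7/2}+|t|^{\frac18}\|w(t)\|_4+|t|^{\frac3{16}}\|w(t)\|_{\dot H^{7/8}}\leq C.
\end{equation}
We exploit this bound through a form of the vanishing lemma of Lions \cite{Lions}.

\begin{lemma}\label{lem.lions}
A bounded sequence $w_n$ in $L^{7/2}\cap\dot H^{7/8}(\R^3)$ is precompact in $L^4_{loc}$. If moreover $\|w_n\|_{L^4_{uloc}}\to0$, then $\|w_n\|_4\to0$.
\end{lemma}

\begin{proof}
Let $w^h$ be the mollification of $w$ at scale $h\leq1$. Since $\dot H^{3/4}\subseteq L^4$, we have $\|w-w^h\|_4\leq Ch^{\frac18}\|w\|_{\dot H^{7/8}}$. This gives the first claim. The second follows by combining it with
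\begin{equation*}
\|w^h\|_4\leq\|w\|_{7/2}^{7/8}\|w^h\|_\infty^{1/8}\leq C\|w\|_{7/2}^{7/8}\big(h^{-\frac34}\|w\|_{L^4_{uloc}}\big)^{1/8}.\qedhere
\end{equation*}
\end{proof}

Let $C_0\geq1$ bound the norm of $S_G(t)$ on $L^4_\sigma(G)$, for both choices of $G$.

\begin{lemma}\label{lem.small}
There is $\ep_0>0$ such that, if $U\in\cA(G)$ and $|t_0|^{\frac18}\|U(t_0)\|_4\leq\ep_0$, then $\|U(t)\|_4\leq2C_0\|U(t_0)\|_4$ for $t_0<t<0$. In particular, if $U\neq0$, then $|t|^{\frac18}\|U(t)\|_4>\ep_0$ for all sufficiently negative $t$.
\end{lemma}

\begin{proof}
By \eqref{e.mildancient} and \eqref{e.oseen}, the continuous function $y(t)=\sup_{[t_0,t]}\|U\|_4$ satisfies $y\leq C_0\|U(t_0)\|_4+C|t_0|^{\frac18}y^2$. The first claim follows. If its hypothesis holds along a sequence $t_0\to-\infty$, then $U=0$.
\end{proof}

\section{Locality estimates for the Stokes semigroup}\label{sec.local}

\subsection{Comparison of two domains}
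We say that $\Omega$ is \emph{$(R,\delta)$-close to $\R^3$} if $B_R\subseteq\Omega$. We say that $\Omega$ is \emph{$(R,\delta)$-close to $\R^3_+$} if $\Omega\cap B_R=\{x_3>h(x')\}\cap B_R$, where $h:\R^2\to\R$ satisfies $h(0)=0$, $|\nabla h|\leq\frac1{10}$ and $|h|\leq\delta$. Nothing is assumed outside $B_R$.

\begin{proposition}\label{prop.local}
There are absolute constants $C$ and $\gamma\in(0,\frac18]$ with the following property. Let $\Omega$ be $(R,\delta)$-close to $G$, let $\sqrt t\leq\rho\leq R$ and put $\ep=\rho/R+\delta/\sqrt t$. If $\varphi,F\in L^2(\R^3)$ vanish outside $B_\rho$, then
\begin{align}
\|(S_\Omega-S_G)(t)\varphi\|_2+t^{\frac12}\|\nabla(S_\Omega-S_G)(t)\varphi\|_2&\leq C\ep^\gamma\|\varphi\|_2,\label{e.localS}\\
\|(O_\Omega-O_G)(t)F\|_4&\leq C\ep^\gamma t^{-\frac78}\|F\|_2.\label{e.localO}
\end{align}
\end{proposition}

As in \cite{DHP,MMP}, we go through the resolvent problem. Since no kernel is available in $\Omega$, we use Widman's hole filling \cite{Widman} and a translation argument in the manner of \cite{Savare}. The pressure never appears.

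\begin{proof}
By scaling, $t=1$. By \eqref{e.L2} and \eqref{e.oseen} we may assume $\ep\leq\frac1{100}$. Let $D$ be $\Omega$ or $G$. For real $\lambda\geq1$ put
\begin{equation*}
(v,w)_\lambda:=\lambda\langle v,w\rangle+\langle\nabla v,\nabla w\rangle,\quad|v|_\lambda^2:=(v,v)_\lambda,\quad N_D(\lambda):=(\lambda+{\bf A}_D)^{-1}\mathbb P_D.
\end{equation*}
The constants below do not depend on $\lambda$.

\step1 Decay. Let $v\in H^1_{0,\sigma}(D)$ satisfy $(v,w)_\lambda=0$ for all $w\in H^1_{0,\sigma}(D)$ which vanish on $B_\rho$. For $\rho\leq r\leq R/4$, let $\chi_r\in C_0^\infty(B_{2r})$ equal $1$ on $B_r$, with $|\nabla\chi_r|\leq C/r$. After rescaling, the sets $D_r=D\cap(B_{2r}\setminus\overline{B_r})$ are connected Lipschitz domains with uniform character, and $v\cdot\nabla\chi_r$ has mean zero on $D_r$. Bogovskii's theorem \cite[Section III.3]{Galdi} provides $\zeta_r\in H^1_0(D_r)$ with
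\begin{equation*}
\nabla\cdot\zeta_r=v\cdot\nabla\chi_r,\qquad\|\zeta_r\|_2+r\|\nabla\zeta_r\|_2\leq C\|v\|_{L^2(D_r)}.
\end{equation*}
The field $v_r:=\chi_rv-\zeta_r$ is divergence-free and vanishes outside $D\cap B_{2r}$. Translating it slightly upward and mollifying, we see that $v_r\in H^1_{0,\sigma}(D)$.

Let $E(r)=\int_{|x|>r}(\lambda|v|^2+|\nabla v|^2)$. The field $v-v_r$ vanishes on $B_r$ and equals $v$ outside $B_{2r}$. Since $r^{-2}\leq\lambda$, its energy in $D_r$ is at most $C(E(r)-E(2r))$. Hence $(v,v-v_r)_\lambda=0$ yields $E(2r)\leq C(E(r)-E(2r))$, that is $E(2r)\leq\frac C{C+1}E(r)$. By iteration, for an absolute $\gamma_0\in(0,1)$,
\begin{equation}\label{e.hole}
E(r)^{\frac12}+|v-v_r|_\lambda\leq C(\rho/r)^{\gamma_0}|v|_\lambda,\qquad\rho\leq r\leq R/4.
\end{equation}

\step2 Data $\varphi$. Let $\|\varphi\|_2=1$, $v=N_G(\lambda)\varphi$ and $v'=N_\Omega(\lambda)\varphi$, so that $|v|_\lambda,|v'|_\lambda\leq1$. Put $I(w)=\frac12|w|_\lambda^2-\langle\varphi,w\rangle$. Then
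\begin{equation}\label{e.min}
\begin{aligned}
I(w)-I(v)&=\tfrac12|w-v|_\lambda^2&&\mbox{for }w\in H^1_{0,\sigma}(G),\\
I(w)-I(v')&=\tfrac12|w-v'|_\lambda^2&&\mbox{for }w\in H^1_{0,\sigma}(\Omega).
\end{aligned}
\end{equation}
Let $w$ and $w'$ be the translates of $v_{R/4}$ and $v'_{R/4}$ by $2\delta e_3$. Each of them belongs to both spaces. Translation preserves $|\cdot|_\lambda$, and it changes the pairing with $\varphi$ by at most $2\delta$ times the $L^2$ norm of the gradient. With $\ep_1=\delta+(\rho/R)^{\gamma_0}$, we therefore deduce from \eqref{e.hole} and \eqref{e.min} that
\begin{equation*}
I(w)\leq I(v)+C\ep_1,\qquad I(v)\leq I(w')\leq I(v')+C\ep_1.
\end{equation*}
By \eqref{e.min} again, $w$ is within $C\ep_1^{1/2}$ of both $v$ and $v'$. Thus
\begin{equation}\label{e.resphi}
|(N_\Omega-N_G)(\lambda)\varphi|_\lambda\leq C\big(\delta+(\rho/R)^{\gamma_0}\big)^{\frac12}\|\varphi\|_2.
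\end{equation}
This argument only used $1\leq\rho\leq R/4$ and $\delta\leq\frac1{100}$.

\step3 Data $F$. Let $\|F\|_2=1$. Define $v^D\in H^1_{0,\sigma}(D)$ by $(v^D,w)_\lambda=\langle F,\nabla w\rangle$ for all $w\in H^1_{0,\sigma}(D)$. Then $|v^D|_\lambda\leq1$ and $\langle v^D,\varphi\rangle=\langle F,\nabla N_D(\lambda)\varphi\rangle$ for every $\varphi\in L^2(\R^3)$. Take $r=\sqrt{\rho R}$. We estimate $v^\Omega-v^G$ in $L^2(B_r)$ by duality, using \eqref{e.resphi} with $r$ in place of $\rho$. Outside $B_r$ we use \eqref{e.hole}. We obtain $\|v^\Omega-v^G\|_2\leq C\ep^{\gamma_0/4}$.

\step4 The semigroup. By Steps 2 and 3, the operators
\begin{equation*}
(N_\Omega-N_G)(\lambda){\bf 1}_{B_\rho}:L^2\to H^1,\qquad{\bf 1}_{B_\rho}\nabla(N_\Omega-N_G)(\lambda):L^2\to L^2
\end{equation*}
have norm at most $C\ep^{\gamma_0/4}$ for $\lambda\geq1$. By the spectral theorem they are holomorphic and uniformly bounded on the sector $|\arg(\lambda-1)|\leq\frac{3\pi}4$. The three lines theorem in the variable $\log(\lambda-1)$ bounds them by $C\ep^{\gamma_0/24}$ on the contour $\Gamma=\{|\arg(\lambda-1)|=\frac{5\pi}8\}$. The Dunford formula
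\begin{equation*}
S_D(1)=\frac1{2\pi i}\int_\Gamma e^\lambda N_D(\lambda)\,d\lambda
\end{equation*}
now gives \eqref{e.localS}. By duality it also gives $\|(O_\Omega-O_G)(1)F\|_2\leq C\ep^{\gamma_0/24}\|F\|_2$. Interpolating with the $L^6$ bound which follows from \eqref{e.L2}, we get \eqref{e.localO} with $\gamma=\gamma_0/96$.
\end{proof}

The set $G\cap B_R$ is $(R,0)$-close to $G$, and the range of its Oseen operator consists of fields vanishing outside $B_R$. Hence, if $F$ vanishes outside $B_\rho$ and $\sqrt t\leq\rho\leq R$,
\begin{equation}\label{e.offdiag}
\|O_G(t)F\|_{L^4(|x|>R)}\leq C(\rho/R)^\gamma t^{-\frac78}\|F\|_2.
\end{equation}

\subsection{Passage to the limit}

\begin{lemma}\label{lem.limit}
Let $\Omega_n$ be $(R_n,\delta_n)$-close to $G$, with $R_n\to\infty$ and $\delta_n\to0$. Let $T_n\in(0,\infty]$ tend to $\infty$. Assume that $|t|^{\frac18}\|u_n(t)\|_4\leq M$ on $(-T_n,0)$ and that
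\begin{equation*}
u_n(t)=b_n(t)+\int_{-T_n}^tO_{\Omega_n}(t-s)(u_n\otimes u_n)\,ds,
\end{equation*}
where $\|b_n(t)\|_4\to0$ for each $t$. Then there is $U\in\cA_M(G)$ such that, along a subsequence, $u_n(t)\to U(t)$ in $L^4_{loc}(\R^3)$ for every $t<0$.
\end{lemma}

\begin{proof}
Let $F_n=u_n\otimes u_n$, extended by zero for $s\leq-T_n$. Along a subsequence, $|s|^{\frac14}F_n$ converges weakly-$*$ in $L^\infty(-\infty,0;L^2)$ to a limit $|s|^{\frac14}F$. Put $U(t)=\int_{-\infty}^tO_G(t-s)F\,ds$. For $\varphi\in C_0^\infty(\R^3)$ and $s<t$, \eqref{e.localS} shows that $\nabla S_{\Omega_n}(t-s)\varphi\to\nabla S_G(t-s)\varphi$ in $L^2$. By \eqref{e.oseen} and duality, the norms of these fields are at most $C(t-s)^{-\frac78}\|\varphi\|_{4/3}$. Dominated convergence gives $\langle u_n(t),\varphi\rangle\to\langle U(t),\varphi\rangle$ for every $t$. The convergence is strong in $L^4_{loc}$ by \eqref{e.gain} and Lemma \ref{lem.lions}. It follows that $F=U\otimes U$ and ${\sf M}(U)\leq M$.
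\end{proof}

We call this mode of convergence \emph{local convergence}. The functional ${\sf M}$ is lower semicontinuous for it.

\begin{remark}\label{rem.translate}
Let $U_n\in\cA_M(G)$ and assume that $B(x_n,1)$ meets $G$. Then a subsequence of $U_n(x_n+\cdot,\cdot)$ converges locally to a translate of an element of $\cA_M(\R^3)\cup\cA_M(\R^3_+)$. Indeed, if $G=\R^3$ or if the heights of the points $x_n$ are unbounded, Lemma \ref{lem.limit} applies with limit domain $\R^3$. Otherwise we apply it to the tangential translates, and we extract so that the heights converge.
\end{remark}

\section{A compact family of ancient solutions}\label{sec.compact}

Given $\Lambda>1$, we denote by $\theta$ the dilation
\begin{equation*}
(\theta U)(x,t):=\Lambda^{-\frac12}U(\Lambda^{-\frac12}x,\Lambda^{-1}t).
\end{equation*}
It is a bijection of $\cA(G)$ which preserves ${\sf M}$.

\begin{proposition}\label{prop.family}
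Assume that $\cA(G)\neq\{0\}$. There exist $\Lambda\geq4$ and a nonempty set $\cK\subseteq\cA(G)$ with $\theta\cK=\cK$, which is compact for the convergence in $L^4(\R^3)$ locally uniformly in time. Moreover, there are $C$ and $\beta\in(0,\gamma)$ such that, for all $U\in\cK$, $t<0$ and $K>0$,
\begin{gather}
\ep_0\leq|t|^{\frac18}\|U(t)\|_4\leq C,\label{e.size}\\
|t|^{\frac18}\|U(t)\|_{L^4(|x|>K\sqrt{|t|})}\leq CK^{-\beta}.\label{e.tail}
\end{gather}
\end{proposition}

Step 1 below is a soft version of the backward propagation of concentration in \cite{Tao}. For concentration at Type I singular points see \cite{BP,ABP}. Step 2 is a minimal element argument in the tradition of \cite{KM,RS}, which Poulon \cite{Poulon} applied to Leray's rate in Sobolev spaces.

\begin{proof}
Fix $M$ such that $\cA_M(G)\neq\{0\}$. By \eqref{e.duhamel}, \eqref{e.gain} and Lemma \ref{lem.lions}, there is $c>0$ such that, for all $W\in\cA_M(\R^3)\cup\cA_M(\R^3_+)$,
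\begin{equation}\label{e.c}
\|W(-1)\|_{L^4_{uloc}}\leq c\quad\Longrightarrow\quad\|W(-1)\|_4\leq\ep_0.
\end{equation}
Choose $\Lambda\geq4$ with $2C_0\ep_0\Lambda^{-\frac18}<c$. Call $(x,t)$ \emph{active} for $U$ if
\begin{equation*}
|t|^{\frac18}\|U(t)\|_{L^4(B(x,\sqrt{|t|}))}\geq c.
\end{equation*}

\step1 Concentration at the origin. We claim that there is $R_0$ with the following property: if $(x,t)$ is active for $U\in\cA_M(G)$, then so is some $(\tilde x,\Lambda t)$ with $|\tilde x-x|\leq R_0\sqrt{|t|}$.

By scaling, take $t=-1$. If the claim fails, there are $U_n$ and active points $(x_n,-1)$ such that no $(\tilde x,-\Lambda)$ with $|\tilde x-x_n|\leq n$ is active. Let $W$ be a limit of translates given by Remark \ref{rem.translate}. Then $\|W(-1)\|_4\geq c$, while $\Lambda^{\frac18}\|W(-\Lambda)\|_{L^4(B(x,\sqrt\Lambda))}\leq c$ for all $x$. The rescaled form of \eqref{e.c} and Lemma \ref{lem.small} give $\|W(-1)\|_4\leq2C_0\ep_0\Lambda^{-\frac18}<c$. This contradiction proves the claim.

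Let $U\in\cA_M(G)$ be nonzero. By Lemma \ref{lem.small} and \eqref{e.c} it has an active point, which after a rescaling is $(x_0,-1)$. The claim provides active points $(x_j,-\Lambda^j)$ with $|x_j|\leq(|x_0|+R_0)\Lambda^{j/2}$. Hence, with $R_1=|x_0|+R_0+1$,
\begin{equation}\label{e.K0}
\|(\theta^{j}U)(-1)\|_{L^4(B_{R_1})}\geq c
\end{equation}
for all $j\leq0$. Let $\cK_0$ be the set of elements of $\cA_M(G)$ which satisfy \eqref{e.K0} for all $j\in\Z$. It is invariant under $\theta^{\pm1}$ and closed under local convergence. It is not empty, since it contains the local limits of $\theta^jU$ as $j\to-\infty$.

\step2 Compactness. By Lemma \ref{lem.limit}, ${\sf M}$ attains its infimum $M_*$ on $\cK_0$. Let $\cK$ be the set of minimizers. Clearly $\theta\cK=\cK$. If the lower bound in \eqref{e.size} failed, $U$ would be bounded in $L^4$ near $t=0$ by Lemma \ref{lem.small}, contradicting \eqref{e.K0} as $j\to+\infty$.

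Let $U_n\in\cK$. After extraction, $U_n$ converges locally to some $U\in\cK$. Suppose that $U_n(t)$ does not converge to $U(t)$ in $L^4(\R^3)$ for some $t$. By Lemma \ref{lem.lions}, along a subsequence there are points $x_n$ such that $\|U_n(t)-U(t)\|_{L^4(B(x_n,1))}$ stays away from zero. Necessarily $|x_n|\to\infty$. Thus a subsequence of $U_n(x_n+\cdot,\cdot)$ converges locally to a nonzero $W$, as in Remark \ref{rem.translate}. For fixed $R$ the balls $B_R$ and $B(x_n,R)$ are eventually disjoint, so that
\begin{equation*}
|s|^{\frac12}\|U(s)\|_4^4+|s|^{\frac12}\|W(s)\|_4^4\leq M_*^4\qquad\mbox{for all }s<0.
\end{equation*}
By Lemma \ref{lem.small}, the second term exceeds $\ep_0^4$ for all sufficiently negative $s$. A local limit $U'\in\cK_0$ of $\theta^jU$, $j\to-\infty$, then satisfies ${\sf M}(U')^4\leq M_*^4-\ep_0^4$, which is impossible.

So $U_n(t)\to U(t)$ in $L^4(\R^3)$ for every $t$. By \eqref{e.duhamel},
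\begin{equation*}
\|U_n(t)-U(t)\|_4\leq C\int_{-\infty}^t(t-s)^{-\frac78}|s|^{-\frac18}\|U_n(s)-U(s)\|_4\,ds.
\end{equation*}
On a compact interval of times $t$, the part $t-s<h$ of the integral is $O(h^{\frac18})$, and the rest tends to zero uniformly by dominated convergence. Hence $\cK$ is compact.

\step3 Rate of decay. Let $\tau(K)$ be the supremum of the left-hand side of \eqref{e.tail} over $U\in\cK$ and $t<0$. By invariance it suffices to take $t\in[-\Lambda,-1]$ in this supremum, so compactness gives $\tau(K)\to0$ as $K\to\infty$.

Let $K\geq1$. We estimate \eqref{e.duhamel} in $L^4(|x|>K)$ at $t=-1$; other times follow by scaling. The times $s<-K^{\frac13}$ contribute at most $CK^{-\frac1{24}}$. For the remaining times we split $U\otimes U$ at $|x|=K^{\frac56}$. By \eqref{e.offdiag} the inner part contributes at most $CK^{-\frac\gamma6}$. Since $K^{\frac56}\geq K^{\frac23}\sqrt{|s|}$, the outer part contributes at most $C\tau(K^{\frac23})^2$. Thus
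\begin{equation}\label{e.recursion}
\tau(K)\leq C_1K^{-\frac\gamma6}+C_1\tau(K^{\frac23})^2.
\end{equation}
Choose $K_0>1$ with $4C_1\tau(K_0)\leq1$ and $4C_1^2K_0^{-\gamma/12}\leq1$. Then choose $0<\beta\leq\frac\gamma{12}$ with $K_0^{3\beta/2}\leq2$. The inequality $2C_1\tau(K)\leq K^{-\beta}$ holds on $[K_0,K_0^{3/2}]$. If it holds at $K^{\frac23}\geq K_0$, then \eqref{e.recursion} gives $2C_1\tau(K)\leq\frac12K^{-\beta}+\frac12K^{-4\beta/3}\leq K^{-\beta}$. So it holds for all $K\geq K_0$, and \eqref{e.tail} follows.
\end{proof}

\begin{remark}\label{rem.decay}
Let $U$ be a mild ancient solution in $\R^3$ with $\sqrt{|t|}\,|U|$ bounded. Assume that $\sqrt{|t|}\,|U(x,t)|\to0$ uniformly as $|x|/\sqrt{|t|}\to\infty$. Step 3 can be run in $L^\infty$, with the bound $C(|x|+\sqrt t)^{-4}$ on the kernel of $O_{\R^3}(t)$ in place of \eqref{e.offdiag}. It gives a power decay in $|x|/\sqrt{|t|}$, hence \eqref{e.ancient} for large $q$. Thus $U\in\cA(\R^3)$.

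Note also that if $U\in\cA(G)$ is nonzero and discretely self-similar, one may take $\cK=\{U\}$. Theorem \ref{thm.main} then holds with this very profile.
\end{remark}

\section{The linearized equations}\label{sec.linear}

From now on we work on the time interval $[-1,0)$. For $0\leq\alpha<\frac18$, let $X_\alpha$ be the Banach space of fields $w\in C([-1,0);L^4(\R^3))$ such that
\begin{equation*}
\|w\|_{X_\alpha}:=\sup_{-1\leq t<0}|t|^{\frac18-\alpha}\|w(t)\|_4<\infty.
\end{equation*}
Its elements need not be divergence-free. We write
\begin{equation*}
(S_\Omega\psi)(t):=S_\Omega(t+1)\psi,\qquad(\cT_\Omega F)(t):=\int_{-1}^tO_\Omega(t-s)F(s)\,ds.
\end{equation*}
By \eqref{e.oseen} and \eqref{e.beta}, with a constant independent of $\Omega$,
\begin{equation}\label{e.T}
\|\cT_\Omega F\|_{X_\alpha}\leq C_\alpha\sup_{-1\leq s<0}|s|^{\frac14-\alpha}\|F(s)\|_2.
\end{equation}

\begin{proposition}\label{prop.inverse}
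Let $\cK$ be given by Proposition \ref{prop.family}. For every $\alpha\in(0,\frac1{16})$ outside a countable set, there exist $U\in\cK$, a finite-dimensional space $Z\subseteq\Cs(G)$ and a bounded linear map $g\mapsto(w,\xi)$ from $X_{2\alpha}$ to $X_\alpha\times Z$ such that
\begin{equation}\label{e.linear}
w=S_G\xi+\cT_G\big(U\odot(w+g)\big).
\end{equation}
\end{proposition}

The loss from $2\alpha$ to $\alpha$ is the price paid for the lack of uniform hyperbolicity. The quadratic nonlinearity will compensate for it exactly.

We use the following form of the multiplicative ergodic theorem for operators which need not be invertible. The splitting is due to Froyland, Lloyd and Quas \cite{FLQ}, see also \cite{GTQ}. For the bounds with tempered constants see \cite{BD}.

\begin{proposition}[\cite{FLQ,GTQ,BD}]\label{prop.met}
Let $\theta$ be a homeomorphism of a compact metric space $\cK$, with an ergodic invariant probability measure. Let $E$ be a separable Banach space and let $L:\cK\to\mathcal L(E)$ be norm continuous. For $U\in\cK$ and $m\geq n\geq0$ write $L_{m,n}=L(\theta^{m-1}U)\cdots L(\theta^nU)$. Assume that, for all $U$ and $m$, the distance from $L_{m,0}$ to the compact operators is at most $Cr_0^m$.

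Then, for every $r>r_0$ outside a countable set and for almost every $U$, there are finite rank projections $\Pi_n$, $n\geq0$, with the following properties. We have $L_{m,n}\Pi_n=\Pi_mL_{m,n}$, and $L_{m,n}$ maps the range of $\Pi_n$ bijectively onto that of $\Pi_m$, with inverse denoted by $L_{n,m}$. For every $\ep>0$,
\begin{equation}\label{e.dichotomy}
\begin{aligned}
\|L_{m,n}(1-\Pi_n)\|&\leq C_\ep\,r^{m-n}e^{\ep n}&&\mbox{for }m\geq n\geq0,\\
\|L_{m,n}\Pi_n\|&\leq C_\ep\,r^{m-n}e^{\ep n}&&\mbox{for }n\geq m\geq0.
\end{aligned}
\end{equation}
\end{proposition}

The excluded values of $r$ are the exponentials of the Lyapunov exponents. The range of $\Pi_n$ is the sum of the Oseledets spaces at $\theta^nU$ with exponent larger than $\log r$, and $\Pi_n=0$ if there is no such exponent.

\begin{proof}[Proof of Proposition \ref{prop.inverse}]
Let $E=L^4_\sigma(G)$, $t_n=-\Lambda^{-n}$ and $D_nv=\Lambda^{-\frac n2}v(\Lambda^{-\frac n2}\cdot)$, so that $\|D_nv\|_4=|t_n|^{\frac18}\|v\|_4$. For $U\in\cK$, $\xi\in E$ and $g\in X_{2\alpha}$, \eqref{e.linear} is a linear Volterra equation with a locally integrable kernel. It has a unique solution $w\in C([-1,0);E)$. We have to choose $\xi$ so that $w\in X_\alpha$.

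\step1 The cocycle. Take $g=0$ and set $L(U)\xi:=D_1w(t_1)$. By Gronwall's inequality, $L$ is norm continuous on $\cK$. By scale invariance, $L_{m,0}\xi=D_mw(t_m)$.

The map $\xi\mapsto\cT_G(U\odot w)(t_m)$ is compact on $E$. Indeed, $E$ is reflexive, so it suffices to consider a sequence $\xi_k\rightharpoonup0$. The solutions $w_k$ are bounded on $[-1,t_m]$, and $w_k(s)\rightharpoonup0$ for each $s$. For $s>-1$, the first term of \eqref{e.linear} is bounded in $W^{1,4}$ by \eqref{e.LpLq}, and the second obeys \eqref{e.gain}. Hence $w_k(s)\to0$ in $L^4_{loc}$. As $U(s)\in L^4$, we get $\|U(s)\odot w_k(s)\|_2\to0$, and we conclude by dominated convergence.

So $L_{m,0}$ differs by a compact operator from $D_mS_G(t_m+1)$, whose norm is at most $C_0\Lambda^{-\frac m8}$. The homeomorphism $\theta$ of $\cK$ has an ergodic invariant measure by the Krylov-Bogolyubov theorem. We apply Proposition \ref{prop.met} with $r_0=\Lambda^{-\frac18}$ and $r=\Lambda^{-\alpha}$, and we fix $U$ satisfying its conclusion.

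\step2 The inhomogeneous equation. Let $\|g\|_{X_{2\alpha}}\leq1$ and $w_n=D_nw(t_n)$. Rescale $[t_n,t_{n+1}]$ to $[t_0,t_1]$ and recall that ${\sf M}(\theta^nU)=M_*$. We obtain
\begin{equation*}
w_{n+1}=L(\theta^nU)w_n+h_{n+1},\qquad\|h_{n+1}\|_4\leq C\Lambda^{-2\alpha n},
\end{equation*}
where $h_{n+1}\in E$ depends only on $g$, and linearly so. In the same way,
\begin{equation}\label{e.between}
\sup_{t_n\leq t\leq t_{n+1}}|t|^{\frac18}\|w(t)\|_4\leq C\big(\|w_n\|_4+\Lambda^{-2\alpha n}\big).
\end{equation}
Since $\Cs(G)$ is dense in $E$ and $\Pi_0$ has finite rank, there is a subspace $Z\subseteq\Cs(G)$ which $\Pi_0$ maps bijectively onto its range. Define $\xi\in Z$ by
\begin{equation*}
\Pi_0\xi=-\sum_{n\geq1}L_{0,n}\Pi_nh_n.
\end{equation*}
With $w_0=\xi$, the solution of the recursion is
\begin{equation*}
w_m=L_{m,0}(1-\Pi_0)\xi+\sum_{1\leq n\leq m}L_{m,n}(1-\Pi_n)h_n-\sum_{n>m}L_{m,n}\Pi_nh_n.
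\end{equation*}
Take $e^\ep=\Lambda^{\alpha/2}$ in \eqref{e.dichotomy}. The term of index $n$ in these sums is at most $C\Lambda^{-\alpha m}\Lambda^{-\alpha n/2}$. Hence all the series converge, $\|\xi\|_4\leq C$ and $\|w_m\|_4\leq C\Lambda^{-\alpha m}$. By \eqref{e.between}, $\|w\|_{X_\alpha}\leq C$.
\end{proof}

\section{Construction of blow-up solutions}\label{sec.construction}

\subsection{The effect of the domain is subcritical}
For $\kappa\in(0,1)$, we say that $\Omega$ is \emph{$\kappa$-flat} if it is $(R,\kappa R^2)$-close to $G$ for all $R\leq1/\kappa$. For instance, $G\cap B_{1/\kappa}$ is $\kappa$-flat. If $x_j$ is modelled on $G$, then $r^{-1}Q_j^{-1}(\Omega-x_j)$ is $Cr$-flat for small $r$. With $\beta$ as in \eqref{e.tail}, we put
\begin{equation*}
\|F\|_*:=\sup_{K\geq0}\ \sup_{-1\leq s<0}(1+K)^\beta|s|^{\frac14}\|F(s)\|_{L^2(|x|>K\sqrt{|s|})}.
\end{equation*}
By Proposition \ref{prop.family}, $\|U\odot v\|_*\leq C\|v\|_{X_0}$ for $U\in\cK$.

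\begin{lemma}\label{lem.flat}
Let $\Omega$ be $\kappa$-flat and let $\eta=\beta/16$.

{\rm (i)} We have $\|(\cT_\Omega-\cT_G)F\|_{X_\eta}\leq C\kappa^{2\eta}\|F\|_*$.

{\rm (ii)} Let $Y\subseteq\Cs(G)$ be finite-dimensional. Then $Y\subseteq\Cs(\Omega)$ for small $\kappa$, and the norm of $S_\Omega-S_G:Y\to X_\eta$ tends to zero with $\kappa$, uniformly in $\Omega$.
\end{lemma}

\begin{proof}
(i) Let $\|F\|_*=1$ and $-1\leq s<t<0$. Put
\begin{equation*}
\mu=\kappa\sqrt{|s|},\qquad\rho=\mu^{-\frac18}\sqrt{|s|},\qquad R=\mu^{-\frac14}\sqrt{|s|}.
\end{equation*}
Then $\sqrt{t-s}\leq\rho\leq R\leq1/\kappa$, and
\begin{equation*}
\frac\rho R+\frac{\kappa R^2}{\sqrt{t-s}}\leq2\mu^{\frac18}\Big(\frac{|s|}{t-s}\Big)^{\frac12}.
\end{equation*}
We apply \eqref{e.localO} to the part of $F(s)$ in $B_\rho$. The remaining part has $L^2$ norm at most $\mu^{\beta/8}|s|^{-\frac14}$, and we apply \eqref{e.oseen} to it. Since $\beta<\gamma\leq\frac18$, we find
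\begin{equation*}
\|(O_\Omega-O_G)(t-s)F(s)\|_4\leq C\kappa^{2\eta}(t-s)^{-\frac{15}{16}}|s|^{-\frac3{16}+\eta}.
\end{equation*}
It remains to integrate in $s$ by \eqref{e.beta}.

(ii) The inclusion is clear. Let $\psi\in Y$ and let $D$ be $\Omega$ or $G$. The spectral theorem gives $\|S_D(t)\psi-\psi\|_2\leq t^{\frac12}\|\nabla\psi\|_2$ and $\|\nabla S_D(t)\psi\|_2\leq\|\nabla\psi\|_2$. Hence $\|(S_\Omega-S_G)(t)\psi\|_4\leq Ct^{\frac18}\|\nabla\psi\|_2$, which handles small $t$. For $t\leq1$ bounded away from zero, we use \eqref{e.localS} with $R=\kappa^{-\frac14}$ and $\delta=\kappa^{\frac12}$.
\end{proof}

\subsection{The fixed point argument}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We apply Proposition \ref{prop.family} to each model domain which occurs, with a common $\beta$. We then choose $\alpha$ with $0<2\alpha\leq\eta$ for which Proposition \ref{prop.inverse} holds in each of them. This gives $U_j$ and $Z_j$. We shall fix below fields $\phi_j\in\Cs(G_j)$ close to $U_j(-1)$ in $L^4$, and take $Y_j=Z_j+\R\phi_j$.

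\step1 Rescaling. We rescale the problem so that $[0,T)$ becomes $[-1,0)$. The domain becomes $\Omega_T=T^{-\frac12}\Omega$, and the points become $y_j=T^{-\frac12}x_j$. We transport $G_j$, $U_j$, $Z_j$ and $\phi_j$ by the rigid motion $x\mapsto y_j+Q_jx$, without changing their names. We write $S,\cT$ for the operators of $\Omega_T$ and $S_j,\cT_j$ for those of $G_j$. With $\kappa=C\sqrt T$, the set $\Omega_T$ is $\kappa$-flat in the frame at each $y_j$, and the balls $B^j=B(y_j,1/\kappa)$ are disjoint.

Let $b$ be the rescaled solution of the Stokes system with data $a$ and $f$. Before rescaling it is bounded in $H^1$, so that $\|b\|_{X_{2\alpha}}\leq CT^{\frac18}$. We seek $\xi_j\in Z_j$ and $u$ such that
\begin{equation}\label{e.goal}
u=b+\sum_jS(\phi_j+\xi_j)+\cT(u\otimes u).
\end{equation}

\step2 The ansatz. Given $g\in X_{2\alpha}$, let $(w_j,\xi_j)$ be its image under the map of Proposition \ref{prop.inverse} for $U_j$. Put
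\begin{gather*}
z=g+\sum_jw_j,\qquad u=\sum_jU_j+z,\\
F_j=U_j\otimes U_j+U_j\odot(w_j+g),\qquad H=\sum_{j\neq k}\big(U_j\otimes U_k+U_j\odot w_k\big).
\end{gather*}
By \eqref{e.mildancient} and \eqref{e.linear},
\begin{equation*}
U_j+w_j=S_j\big(U_j(-1)+\xi_j\big)+\cT_jF_j,\qquad u\otimes u=\sum_jF_j+H+z\otimes z.
\end{equation*}
Therefore \eqref{e.goal} is equivalent to
\begin{equation}\label{e.fixed}
g=\sum_jS_j\big(\phi_j-U_j(-1)\big)+\cT(z\otimes z)+\mathcal E(g),
\end{equation}
where
\begin{equation*}
\mathcal E(g):=b+\sum_j(S-S_j)(\phi_j+\xi_j)+\sum_j(\cT-\cT_j)F_j+\cT H.
\end{equation*}

\step3 The error. The map $\mathcal E$ is affine in $g$. We claim that, for fixed $\phi_j$,
\begin{equation}\label{e.error}
\|\mathcal E(g)\|_{X_{2\alpha}}\leq o(1)\big(1+\|g\|_{X_{2\alpha}}\big)\qquad\mbox{as }T\to0,
\end{equation}
uniformly in $g$. For the two sums this is Lemma \ref{lem.flat}, since $\|F_j\|_*\leq C(1+\|g\|_{X_{2\alpha}})$ in the frame at $y_j$. To treat $H$, note that \eqref{e.tail} gives
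\begin{equation*}
\|{\bf 1}_{\R^3\setminus B^j}U_j\|_{X_{2\alpha}}\leq C\kappa^\beta.
\end{equation*}
Next we apply Lemma \ref{lem.flat} to the right-hand side of \eqref{e.linear} and to the $\kappa$-flat set $G_k\cap B^k$. The operators of this set produce fields which vanish outside $B^k$. Hence
\begin{equation*}
\|{\bf 1}_{\R^3\setminus B^k}w_k\|_{X_{2\alpha}}\leq o(1)\|g\|_{X_{2\alpha}}.
\end{equation*}
For $j\neq k$, every point lies outside $B^j$ or outside $B^k$. So in each product in $H$ one factor obeys one of these two bounds, while the other is bounded in $X_0$. Thus $|s|^{\frac14-2\alpha}\|H(s)\|_2\leq o(1)(1+\|g\|_{X_{2\alpha}})$, and \eqref{e.T} completes the proof of \eqref{e.error}. In particular the Lipschitz constant of $\mathcal E$ is $o(1)$.

\step4 Contraction. Let $z,z'$ correspond to $g,g'$. By \eqref{e.T} and Proposition \ref{prop.inverse},
\begin{equation*}
\|\cT(z\otimes z')\|_{X_{2\alpha}}\leq C\|z\|_{X_\alpha}\|z'\|_{X_\alpha}\leq C_2\|g\|_{X_{2\alpha}}\|g'\|_{X_{2\alpha}},
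\end{equation*}
where $C_2$ depends only on the list of model domains. Let $r=1/(8C_2)$. We now fix the $\phi_j$ so that $C_0\sum_j\|\phi_j-U_j(-1)\|_4\leq r/4$. Then the first term in \eqref{e.fixed} has norm at most $r/4$. By \eqref{e.error}, for small $T$ the right-hand side of \eqref{e.fixed} maps the closed ball of radius $r$ of $X_{2\alpha}$ into itself, with Lipschitz constant at most $\frac12$.

The fixed point yields a solution $u$ of \eqref{e.goal}, with $\psi_j=\phi_j+\xi_j$ bounded in $Y_j$ and $\|u-\sum_jU_j\|_{X_\alpha}\leq C$. Scaling back, we obtain \eqref{e.mild} and \eqref{e.asymptotic}. The fields $[\psi_j]_{j,T}$ are in $\Cs(\Omega)$ by Lemma \ref{lem.flat} (ii).

Finally, \eqref{e.asymptotic}, \eqref{e.size} and \eqref{e.tail} show that $u$ satisfies \eqref{e.rate} and concentrates at each $x_j$. They also show that, outside any neighborhood of these points, the $L^4$ norm of $u(t)$ is $O((T-t)^{-\frac18+\alpha})$. This bound belongs to $L^8(0,T)$ and excludes any other concentration point.
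\end{proof}

\section{Equivalence with the Liouville theorems}\label{sec.equiv}

\begin{proof}[Proof of Theorem \ref{thm.equiv}]
In (i) and (ii), the implication (a)$\Rightarrow$(c) is Theorem \ref{thm.main} with $J=1$ and $a=f=0$, and (c)$\Rightarrow$(b) is trivial.

Let $u$ blow up at Leray's rate in a regular domain $\Omega$. Given $t_n\uparrow T$, points $x_n$ and rotations $Q_n$, put $r_n=\sqrt{T-t_n}$ and
\begin{equation*}
u_n(x,t)=r_nQ_n^{-1}u(x_n+r_nQ_nx,T+r_n^2t),\qquad\Omega_n=r_n^{-1}Q_n^{-1}(\Omega-x_n).
\end{equation*}
These fields satisfy the bound and the integral equation of Lemma \ref{lem.limit}, with $T_n=T/r_n^2$ and $\|b_n(t)\|_4\leq Cr_n^{1/4}$.

Assume that $u$ concentrates at a point $x_0$ modelled on $G$, along the times $t_n$. Take $x_n=x_0$, and let $Q_n$ be the rotation attached to $x_0$. Then $\Omega_n$ is $\kappa_n$-flat with $\kappa_n\to0$, hence $(\kappa_n^{-1/4},\kappa_n^{1/2})$-close to $G$. Lemma \ref{lem.limit} gives $U\in\cA(G)$ with $\|U(-1)\|_{L^4(B_K)}>0$. This proves (b)$\Rightarrow$(a) in both cases.

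We turn to (iii). If one of the Liouville theorems fails, then (i) or (ii) provides blow-up at Leray's rate. Conversely, let $u$ blow up at Leray's rate. The proof of Lemma \ref{lem.small} applies in a regular domain, and the force only adds a bounded term. It gives Leray's bound $\liminf_{t\uparrow T}(T-t)^{\frac18}\|u(t)\|_4>0$. By \eqref{e.gain} and Lemma \ref{lem.lions}, applied to $u_n(-1)-b_n(-1)$, we can choose $x_n$ so that $\|u_n(-1)\|_{L^4(B_1)}$ stays away from zero.

If ${\rm dist}(x_n,\partial\Omega)/r_n$ is unbounded, Lemma \ref{lem.limit} gives a nonzero element of $\cA(\R^3)$. Otherwise we replace $x_n$ by a nearest boundary point, and we let $Q_n$ take $e_3$ to the inner normal there. The sets $\Omega_n$ are then $Cr_n$-flat with $G=\R^3_+$, and $\|u_n(-1)\|_{L^4(B_K)}$ stays away from zero for some fixed $K$. Lemma \ref{lem.limit} gives a nonzero element of $\cA(\R^3_+)$.
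\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), we apply Theorem \ref{thm.main} at one interior point, with an arbitrary $a\in\Cs(\Omega)$. Since $\psi_1$ is bounded in a finite-dimensional space, $\|[\psi_1]_{1,T}\|_2\leq CT^{\frac14}$, which tends to zero with $T$.

For (ii), take $\Omega=\R^3_+$ and $a=0$. The bounds for finite $q$ follow from the proof of Lemma \ref{lem.exponent}, which can be started from $t=0$ because $u_0\in\Cs(\R^3_+)$. By \cite[Theorems 2 and 3]{MMP}, $S_{\R^3_+}(t)u_0$ is bounded in $L^\infty$ and $\|O_{\R^3_+}(t)(u\otimes u)\|_\infty\leq Ct^{-\frac78}\|u\|_8^2$ for $t\leq1$. As $\|u(s)\|_8^2\leq C(T-s)^{-\frac58}$, the bound for $q=\infty$ follows from \eqref{e.mild} and \eqref{e.beta}.
\end{proof}

\end{document}
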